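# A convergent ringdown and tail expansion for waves on subextremal Kerr spacetimes

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove Leaver's expansion for the scalar wave equation on all subextremal Kerr spacetimes. On compact subsets of the exterior, and after a finite time, a wave with smooth compactly supported data is *equal* to the sum of its quasinormal modes and of an integral over the negative imaginary frequency axis. The waiting time depends on the data only through their support, and no symmetry or analyticity is assumed. For each pair of angular quantum numbers, the mode sum and the integral, truncated together at suitable radii, converge exponentially fast. The sum over the angular quantum numbers converges in $\mathcal C^\infty$.

For rotating black holes, the main obstacle is the infinite set of branch points of the spheroidal eigenvalues. We show that at high frequencies these are confined to a region in which the radial equation has no quasinormal solutions.

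## 1. Introduction

The exterior of a Kerr black hole with parameters $|a|<M$ is $\mathbb R_t\times(r_+,\infty)_r\times\mathbb S^2_{\theta,\varphi}$, where $r_-<r_+$ are the roots of $\Delta=r^2-2Mr+a^2$. With $r_a^2=r^2+a^2\cos^2\theta$, its wave operator is given by
$$
r_a^2\Box=\frac{((r^2+a^2)\partial_t+a\partial_\varphi)^2}{\Delta}-\partial_r\Delta\partial_r-\frac{\partial_\theta\sin\theta\,\partial_\theta}{\sin\theta}-\frac{(\partial_\varphi+a\sin^2\theta\,\partial_t)^2}{\sin^2\theta}.
$$
We fix a compact interval $I\subset(r_+,\infty)$ and study
$$
\Box\phi=0,\qquad (\phi,\partial_t\phi)|_{t=0}\ \text{smooth and supported in }I\times\mathbb S^2. \tag{1.1}
$$

Hintz [Hin22] proved the sharp form $\phi=ct^{-3}+O(t^{-4+})$ of Price's law [Pri72]. Before this tail sets in, one observes damped oscillations, the *ringdown*, which no expansion in powers of $t^{-1}$ can detect. Leaver [Lea86] proposed an exact formula containing both effects. One closes the contour of the inverse Fourier transform in the lower half plane and discards the arcs at infinity. What remains is a sum over all quasinormal modes and an integral along a branch cut. We prove this formula.

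A quasinormal mode with azimuthal number $m$ is specified by a pair $q=(\sigma,\Lambda)$ of a frequency and an angular eigenvalue. Its contribution $\phi_q$ to the wave is a residue, equal to $e^{-i\sigma t+im\varphi}$ times a polynomial in $t$ with coefficients depending on $r,\theta$. We write $\beta_{\ell m}(y)$ for the normalized jump at $\sigma=-iy$ of the $\ell$-th spheroidal component of the Fourier transform of the wave. See §2.3 for the definitions.

**Theorem 1.1 (Leaver's expansion).** *Let $|a|<M$. There exist a time $T=T(M,a,I)$, a partition of the quasinormal modes into families $\mathcal M_{\ell m}$, $\ell\ge|m|$, and radii $\rho_k=\rho_k(\ell,m)\in[2^k,2^{k+1}]$ such that every solution of (1.1) satisfies*
$$
\phi=\sum_{m\in\mathbb Z}\ \sum_{\ell\ge|m|}\ \lim_{k\to\infty}\Biggl(\sum_{\substack{q=(\sigma,\Lambda)\in\mathcal M_{\ell m}\\ |\sigma|<\rho_k}}\phi_q+\int_0^{\rho_k}e^{-yt}\beta_{\ell m}(y)\,dy\Biggr) \tag{1.2}
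$$
*for $t>T$ and $r\in I$. Moreover:*

1. *The innermost sum is finite. The limit and the two outer sums converge in $\mathcal C^\infty((T,\infty)\times I\times\mathbb S^2)$.*
2. *For large $k$, the bracket differs from its limit by $O(e^{-(t-T)\rho_k/2})$.*
3. *For all but finitely many $q\in\mathcal M_{\ell m}$, the number $\Lambda$ is the analytic continuation of the $\ell$-th spheroidal eigenvalue from the negative imaginary axis.*

**Remark 1.2.** The sum and the integral in (1.2) are truncated at the same radius, as in Leaver's contour argument, and the operations are performed in the order shown. We do not prove absolute convergence of the mode sum, and we do not determine the smallest possible $T$.

### 1.1. Quasinormal modes and angular branch points

For $a\neq0$, the spheroidal eigenvalues branch at infinitely many complex frequencies. An individual spheroidal component of $\phi$ thus has extra cuts, which do not appear in (1.2), and it is not clear that a quasinormal mode has a well-defined $\ell$. Both issues are resolved by the following result.

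**Theorem 1.2.** *Let $0<|a|<M$ and $m\in\mathbb Z$. For all but finitely many quasinormal modes $(\sigma,\Lambda)$ with azimuthal number $m$, the angular eigenvalue $\Lambda$ is algebraically simple.*

Propositions 3.2 and 4.2 give explicit disjoint regions containing the modes and the branch points.

We now discuss earlier work. The $t^{-3}$ upper bound is due to Donninger–Schlag–Soffer [DSS12] and Tataru [Tat13]. Decay in the full subextremal range was proved in [DRS16], using mode stability [Whi89, SR15]. The leading term on Kerr was found in [Hin22] and by Angelopoulos–Aretakis–Gajic [AAG23]. Later developments include dynamical backgrounds [LO24], higher dimensions [Pet26], and computations of tails to high order [CKNO26]. On Kerr, such tails reflect the behavior of the cut integral at $y=0$.

For a positive cosmological constant there is no cut, and expansions into quasinormal modes with exponentially decaying remainders are known [BH08, Dya11, Vas13]. They are asymptotic as $t\to\infty$. In the asymptotically flat case, the meromorphic continuation of the resolvent was constructed for Schwarzschild in [BM93], and for Kerr by Stucker [Stu24] and Gajic–Warnick [GW24].

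Convergence at a fixed time requires bounds arbitrarily far down in the lower half plane. The closest rigorous result we know is Beyer's theorem [Bey99] for the Pöschl–Teller potential, which is exactly solvable and has no cut. For Schwarzschild there is numerical evidence [And97, CDOW13]. The high overtones were computed by formal complex WKB methods in [MN03, KH07]. The angular branch points were studied in [HG82], and the cancellation of their cuts was argued in [HW74, CKO16]. To our knowledge, (1.2) has not been proved before, even for $a=0$.

### 1.2. Method of proof; outlook

We regard the separated resolvent as a function on the complex curve of all pairs $(\sigma,\Lambda)$, and cover the high frequency part of this curve by two overlapping regions.

In the first region the radial equation has no quasinormal solutions. We prove this by constructing a path in the complex tortoise coordinate along which a quadratic form is monotone. Here we can integrate over the separation constant, as Dyatlov [Dya11] does, and never need to tell the angular eigenvalues apart.

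In the second region the angular eigenvalues are simple, and the phase of a quotient of two Jost functions gives them a locally constant label $\ell$. On each labelled sheet, a minimum modulus estimate provides arcs on which the resolvent is bounded by $e^{C|\sigma|}$. The arcs depend on the sheet, but $C$ does not. This is why a single $T$ works for all $\ell$ and $m$.

We join the regions by a cutoff function. The resulting $\bar\partial$ term replaces the angular cuts, and it disappears as more sheets are included. That the regions overlap for all $|a|<M$ is a quantitative fact, so we keep track of several numerical constants. The use of progressive paths is classical [Olv74]; for black hole overtones, complex paths and the monodromy at the horizon appear in [MN03].

It would be interesting to find the optimal $T$, and to treat the Teukolsky equation.

### 1.3. Outline of the paper

- In §2, we define the terms of (1.2) and treat real and small frequencies.
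- In §3, we estimate the radial Green's function.
- In §4, we locate and label the angular eigenvalues.
- In §5, we prove Theorems 1.1 and 1.2.

## 2. The separated resolvent

### 2.1. Setup

Until §5.3 we assume $a\ne0$. After a reflection and a rescaling, $a=1$ and $M>1$. Put $\varpi=r^2+1$.

Multiply $\phi$ by a smooth function of $t$ which is $0$ for $t\le-1$ and $1$ for $t\ge0$. After enlarging $I$ by a fixed amount, we may thus assume that $\phi$ is the forward solution of $r_a^2\Box\phi=f$, with $f$ smooth and supported in $[-1,0]\times I\times\mathbb S^2$. The Fourier series in $\varphi$ converges in $\mathcal C^\infty$, so we fix $m$ and assume that $f$ is proportional to $e^{im\varphi}$. The transform $\hat f(\sigma)=\int e^{i\sigma t}f\,dt$ is entire, and rapidly decreasing in $\operatorname{Im}\sigma\le0$.

*Conventions.* The letter $C$ denotes constants depending **only on $M$ and $I$**. We write $\|\cdot\|$ for the norm of $H^N(I\times\mathbb S^2)$, with $N$ arbitrary. Constants implicit in $O(\cdot)$, $\lesssim$, $\asymp$ and the word "large" may depend on $m$, $N$, and on $f$ where it occurs. The separated equations convert derivatives into powers of $\sigma$ and $\Lambda$, so pointwise bounds $e^{C|\sigma|}$ on integral kernels give bounds of the same form in $\|\cdot\|$.

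With $z=\cos\theta$, the angular operator is
$$
P(\sigma)=-\partial_z(1-z^2)\partial_z+\frac{m^2}{1-z^2}+\sigma^2(1-z^2).
$$
Let $\Sigma=\{(\sigma,\Lambda):\Lambda\in\operatorname{spec}P(\sigma)\}$, and let $\Pi_\Lambda$ be the Riesz projector. By the numerical range,
$$
\Lambda\in[0,\infty)+[0,1]\sigma^2\quad\text{on }\Sigma. \tag{2.1}
$$
For imaginary $\sigma$ the eigenvalues are real and simple. We call them $\Lambda_{|m|}<\Lambda_{|m|+1}<\cdots$. Since $P(\sigma)-P(0)$ has norm $|\sigma|^2$, each $\Lambda_\ell$ extends as a simple eigenvalue to small $\sigma$ and to the disc $|\sigma|^2<\ell$, with $|\Lambda_\ell-\ell(\ell+1)|\le|\sigma|^2$. There are $O(1+|\sigma|^2)$ other eigenvalues.

The radial equation is
$$
-(\Delta R')'-\Delta^{-1}(\varpi\sigma-m)^2R+\lambda R=0,\qquad \lambda:=\Lambda-2m\sigma. \tag{2.2}
$$
The tortoise coordinate, which satisfies $dr_*=\varpi\Delta^{-1}dr$, is
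$$
r_*=r+b_+\log(r-r_+)-b_-\log(r-r_-)+\text{const},\qquad b_\pm=\frac{2Mr_\pm}{r_+-r_-}.
$$
We choose the real constant so that $\operatorname{Re}r_*(\pm i)=0$.

Put $\tilde\sigma=\sigma-m/\varpi(r_+)$. Let $R_{\mathcal H}$ be the Frobenius solution with leading term $(r-r_+)^{-ib_+\tilde\sigma}/\Gamma(1-2ib_+\tilde\sigma)$; it is entire in $(\sigma,\Lambda)$. Let $R_\infty$ be the solution with $R_\infty\sim r^{-1}e^{i\sigma r_*}$ as $r\to\infty$ in $-\pi<\arg(\sigma r)<2\pi$. It is holomorphic in $(\sigma,\Lambda)$ for $-\pi<\arg\sigma<2\pi$; see [Olv74, Ch. 7]. We denote by $G(\sigma,\Lambda)$ the operator on $I$ with kernel
$$
\frac{R_{\mathcal H}(\min(r,r'))\,R_\infty(\max(r,r'))}{W},\qquad W=\Delta(R_{\mathcal H}'R_\infty-R_{\mathcal H}R_\infty'),
$$
and by $|G|$ the supremum of this kernel.

We shall use Cartan's minimum modulus theorem in the following form, which follows from [Lev64, Ch. I, Theorem 11] by a chain of discs.

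**Lemma 2.1.** *Let $\Omega\subset\mathbb C$ be a domain, $K\subset\Omega$ compact, and $w_0\in\Omega$. There is a constant $c=c(\Omega,K,w_0)$ with the following property. If $F$ is holomorphic on $\Omega$, $|F|\le e^H$, $|F(w_0)|\ge e^{-H}$, and $0<\delta<\frac12$, then $|F|\ge e^{-cH\log(1/\delta)}$ on $K$ outside a union of discs whose radii sum to at most $\delta$.*

### 2.2. Real and small frequencies

**Proposition 2.2.** *The transform $\hat\phi$ is continuous and rapidly decreasing on $\mathbb R$ in the norm $\|\cdot\|$. If $(\sigma,\Lambda)\in\Sigma$ and $\sigma\in\mathbb R\setminus\{0\}$, then $W\ne0$ and $\Pi_\Lambda\hat\phi(\sigma)=G(\sigma,\Lambda)\Pi_\Lambda\hat f(\sigma)$.*

*Proof.* The statement $W\ne0$ is mode stability on the real axis [SR15]. By [Hin22, §4.3], $\phi$ and all its derivatives along $t_*\partial_{t_*}$, $r\partial_r$ and rotations are $O(t_*^{-2}(t_*+r)^{-1})$ for $t_*>1$, uniformly across the event horizon. Here $t_*$ is regular at the horizon and equals $t-r_*$ plus a bounded symbol for large $r$. This gives the first claim. It also shows that $\Pi_\Lambda\hat\phi$ is a multiple of $R_{\mathcal H}$ to the left of $I$ and of $R_\infty$ to the right of $I$. The formula follows by variation of parameters. ∎

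**Lemma 2.3.** *For each $\ell$, we have $W(\sigma,\Lambda_\ell(\sigma))\neq0$ and $|G(\sigma,\Lambda_\ell(\sigma))|=O(1)$ as $\sigma\to0$ in $-\frac\pi2\le\arg\sigma\le\frac{3\pi}2$.*

*Proof.* As long as it is bounded, $\zeta=\Delta R_\infty'/(rR_\infty)$ satisfies
$$
r\zeta'=\ell(\ell+1)-\zeta-\zeta^2+O(r^{-1}+|\sigma|+|\sigma r|^2).
$$
In the variable $\sigma r$, equation (2.2) tends to the spherical Bessel equation as $\sigma\to0$, and a multiple of $R_\infty$ tends to the spherical Hankel function. Fix a small $\delta$ and a large $r_1$. For small $\sigma$ we then have $|\zeta+\ell+1|\le\frac12$ at $r=\delta/|\sigma|$. By the displayed equation, this inequality persists down to $r=r_1$. Hence $R_\infty/R_\infty(r_1)$ tends to the decaying solution at $\sigma=0$, which is real.

This limit is independent of $R_{\mathcal H}|_{\sigma=0}$. Indeed, for $m\ne0$ the latter has nonzero flux $\operatorname{Im}(\Delta R'\bar R)$, and for $m=0$ it is a Legendre polynomial. ∎

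### 2.3. The terms of the expansion

A *quasinormal mode* is a point $q=(\sigma,\Lambda)\in\Sigma$ with $W(q)=0$ and $\arg\sigma\in(-\frac\pi2,0)\cup(\pi,\frac{3\pi}2)$.

The zeros of $W|_\Sigma$ are isolated. Otherwise $W$ would vanish on a branch of $\Sigma$, and continuing this branch to the real axis would contradict Proposition 2.2. By Lemma 2.3, every bounded subset of $\Sigma$ therefore contains only finitely many quasinormal modes.

Given a mode $q=(\sigma_q,\Lambda_q)$, let $\Pi(\sigma)$, for $\sigma$ near $\sigma_q$, be the Riesz projector for the eigenvalues near $\Lambda_q$. Using the holomorphic functional calculus on its range, define
$$
\phi_q=-i\operatorname{Res}_{\sigma=\sigma_q}e^{-i\sigma t}G(\sigma,P(\sigma))\Pi(\sigma)\hat f(\sigma).
$$
Next, put $u_\ell(\sigma)=G(\sigma,\Lambda_\ell(\sigma))\Pi_{\Lambda_\ell(\sigma)}\hat f(\sigma)$ and
$$
\beta_{\ell m}(y)=\frac1{2\pi i}\bigl(u_\ell(ye^{-i\pi/2})-u_\ell(ye^{3i\pi/2})\bigr).
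$$
This is bounded near $y=0$. If either term has a pole on the cut, its path of integration is indented into the adjacent quadrant. Such poles thus belong to the integral in (1.2).

Complex conjugation exchanges the two lower quadrants and replaces $m$ by $-m$. We may therefore work in
$$
\mathcal Q=\{\sigma=-i|\sigma|e^{i\psi}:0\le\psi\le\tfrac\pi2\},\qquad \operatorname{Re}\sigma=|\sigma|\sin\psi.
$$
The two regions of §1.2 are described by the function
$$
Z(\sigma,\Lambda)=\frac{\mathfrak n(|\lambda|/|\sigma|^2)}{\sin\psi},\qquad \mathfrak n(\tau)=\tau\bigl(4+\log_+\tfrac1\tau\bigr),
$$
with $Z=\infty$ for $\psi=0$. Note that $\mathfrak n$ is increasing, and that $\mathfrak n(s\tau)\le s\,\mathfrak n(\tau)$ for $s\ge1$.

## 3. The radial equation

In terms of $x=r_*$ and $u=\varpi^{1/2}R$, equation (2.2) reads
$$
u''+(\sigma^2-\lambda D-V)u=0,\qquad D=\frac\Delta{\varpi^2},\quad V=\frac{2m\sigma}\varpi-\frac{m^2}{\varpi^2}+\frac{(\varpi^{1/2})''}{\varpi^{1/2}}. \tag{3.1}
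$$

### 3.1. The complex tortoise coordinate

**Lemma 3.1.** *The function $r(x)$ extends holomorphically from $\mathbb R$ to both half planes $\pm\operatorname{Re}x>0$. There are numbers $y_1\ge6.7$, $y_2\ge11.56$, and $y_j\ge7j$ for $j\ge3$, such that*
$$
|D(r(x))|\le\frac{2}{3\operatorname{dist}(x,\mathcal S)},\qquad\mathcal S=\{\pm iy_j:j\ge1\}. \tag{3.2}
$$

*Proof.* The metric $|\varpi\Delta^{-1}dr|$ on $\mathbb C\setminus\{r_\pm\}$ is complete and degenerates only at $\pm i$. At these two points the single-valued function $\operatorname{Re}r_*$ vanishes. Hence every path in either half plane lifts, and the monodromy theorem gives the extension.

For $\operatorname{Re}x\ll0$, $r$ is a holomorphic function of $e^{x/b_+}$, and $r\to r_+$ as $\operatorname{Re}x\to-\infty$. For $\operatorname{Re}x\to+\infty$ we have $r\sim x$. It follows that $r(x)\notin(-\infty,r_-)$, since otherwise $r$ would remain in this interval along a horizontal half line, contradicting these limits. Therefore $x\equiv r_*(r(x))$ modulo $2\pi ib_+$, with principal logarithms.

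Write $r=\cot\alpha$ and $r_\pm=\cot\alpha_\pm$. Then $dr_*=-d\alpha/D$, and $D$ is a constant multiple of
$$
\sin^2\alpha\,\sin(\alpha-\alpha_+)\sin(\alpha-\alpha_-).
$$
Move $\alpha$ vertically away from the real axis by a distance $s$. Since $|\sin(v+iw)|^2=\sin^2v+\sinh^2w$, each of the four sine factors grows in modulus by at least $\cosh s$. The point $r$ stays in its half plane $\pm\operatorname{Im}r\geq0$ and tends to $\pm i$. Thus
$$
|D(r)|\,|r_*(r)-r_*(\pm i)|\le\int_0^\infty\frac{ds}{\cosh^4s}=\frac23.
$$
This is (3.2) with $y_1=\operatorname{Im}r_*(i)$, $y_2=2\pi b_+-y_1$, and $y_{j+2}=y_j+2\pi b_+$.

Finally, write $M=1/\cos\vartheta$ with $0<\vartheta<\frac\pi2$. Then $b_\pm=M/\sin\vartheta\pm M$ and $\arg(i-r_\pm)=\frac{3\pi}4\pm\frac\vartheta2$. Hence
$$
y_1=1+\tfrac{3\pi}2M+M\frac{\vartheta}{\sin\vartheta}\in\bigl[2+\tfrac{3\pi}2,\ 1+2\pi M\bigr],\qquad 2\pi b_+\ge2\pi M+4\pi.
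$$
The stated bounds follow. ∎

### 3.2. A region without quasinormal modes

For a solution $R$ of (2.2), let $|R|_0$ denote the value of $|R|+|R'|$ at $x=0$.

**Proposition 3.2.** *There exists $\sigma_0=\sigma_0(m)$ such that for $\sigma\in\mathcal Q$ and $\Lambda\in\mathbb C$ with $\operatorname{Re}\sigma\ge\sigma_0$ and $Z\le8.4$,*
$$
|W|\gtrsim|\sigma|^{-2}|R_{\mathcal H}|_0|R_\infty|_0>0,\qquad |G(\sigma,\Lambda)|\le e^{C|\sigma|}.
$$

*Proof.* Define $\tau$ by $\mathfrak n(\tau)=8.4\sin\psi$. Then $|\lambda|\le\tau|\sigma|^2$ and $\tau\le2.1\sin\psi$.

• *Construction of a path.* For $y\in\mathbb R$, let $d(y)=\operatorname{dist}(iy,\mathcal S)$ and $\hat d=\min(1,\max(d,\psi/50))$. Put
$$
w=\frac{2\tau}{3\max(\tau,d)},\qquad \mu=\tan\bigl(\tfrac12\arcsin w\bigr),\qquad \mu_1=\frac B{|\sigma|}\bigl(\hat d^{-1/2}+\psi\hat d^{-2}\bigr),
$$
where the large constant $B$ is fixed below. Our path is $x(y)=\xi(y)+iy$, where
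$$
\xi(0)=0,\qquad\xi'=0.995\,\psi-\mu-\mu_1.
$$

Since $w\le\frac23$, we have $\frac w2\le\mu\le\frac w2+\frac{w^3}6$ and $\mu\le0.573\,w$. On $y\ge0$, the function $\mu$ is therefore at most $0.128\,\tau$ plus a sum of bumps. The $j$-th bump is symmetric about $y_j$, is supported in $|y-y_j|\le3$, and has integral at most $\tau(\frac23\log\frac3\tau+0.15)$. Counted by mass, the number of bumps to the left of $y$ is at most
$$
\tfrac12\#\{j:y_j<y\}+\tfrac12\#\{j:y_j<y+3\}\le y/5.7,
$$
by the bounds on the $y_j$. Consequently,
$$
\int_0^y\mu+\tau\mathbf 1_{y\ge6.7-\tau}\le y\tau\Bigl(0.128+\frac{\frac23\log\frac3\tau+0.15}{5.7}+\frac1{6.7-\tau}\Bigr).
$$
For $\tau\le1$ the bracket is at most $0.46+0.117\log\frac1\tau$. On $[1,2.1]$ it is convex and at most $0.46$. The right hand side is thus at most $y\,\mathfrak n(\tau)/8.5\le0.989\,\psi y$.

Furthermore, $\mu_1\lesssim B/\operatorname{Re}\sigma$ and $\int_0^y\mu_1\lesssim By/|\sigma|$. Taking $\sigma_0\gg B$, we obtain $\mu+\mu_1\le1$ and
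$$
0.005\,\psi y+\tau\mathbf 1_{y\ge6.7-\tau}\le\xi(y)\le0.995\,\psi y,\qquad y\ge0. \tag{3.3}
$$
As $\xi$ is odd, the path crosses the imaginary axis only at $0$. Moreover, $\operatorname{dist}(x(y),\mathcal S)\ge\max(d,\tau,\psi/50)$.

• *A monotone quantity.* By (3.2), $|\lambda D/\sigma^2|\le w$ on the path. Hence $\kappa=\sigma(1-\lambda D/\sigma^2)^{1/2}$ satisfies $|\kappa|\asymp|\sigma|$ and $|\arg(\kappa/\sigma)|\le\arctan\mu$. Using $\arctan\xi'\le0.995\,\psi-\arctan(\mu+\mu_1)$, we find
$$
0.005\,\psi+\tfrac12\mu_1\le\arg(\kappa\dot x)\le2.8.
$$
Thus $\operatorname{Im}(\kappa\dot x)\gtrsim|\sigma|(\psi+\mu_1)$, with a constant independent of $B$.

The functions $u_\pm=u\pm u'/(i\kappa)$ satisfy
$$
u_\pm'=\pm i\kappa u_\pm+O\bigl(|V/\kappa|+|\kappa'/\kappa|\bigr)(|u_+|+|u_-|).
$$
By (3.2), $|\varpi|\gtrsim\hat d^{1/2}$. Both $D'$ and the last term of $V$ are rational in $r$ and bounded at infinity, and their only poles are at $\pm i$, of order at most four. Therefore
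$$
|V/\kappa|+|\kappa'/\kappa|\lesssim\hat d^{-1/2}+\psi\hat d^{-2}=|\sigma|\mu_1/B.
$$
For large $B$, the form $Q[u]=|u_-|^2-|u_+|^2$ thus obeys
$$
\frac{d}{dy}Q[u]\gtrsim\operatorname{Re}\sigma\,(|u_+|^2+|u_-|^2). \tag{3.4}
$$

• *Conclusion.* By (3.3), $\operatorname{Re}x\to\pm\infty$ as $y\to\pm\infty$, and $\operatorname{sgn}(y)\operatorname{Im}(\sigma x)\ge0.005\,|y|\operatorname{Re}\sigma$. For large $\sigma_0$, the solution $u_{\mathcal H}=O(|e^{-i\tilde\sigma x}|)$ is nontrivial and tends to $0$ as $y\to-\infty$, together with its derivative. The same holds for $u_\infty\sim e^{i\sigma x}$ as $y\to+\infty$.

Normalize both solutions so that $(u_+,u_-)$ is a unit vector at $y=0$. It then has size $\asymp1$ for $|y|\le1/|\sigma|$. At $y=0$, inequality (3.4) gives $Q[u_{\mathcal H}]\gtrsim1/|\sigma|$ and $Q[u_\infty]\le0$. The determinant of the two unit vectors therefore has modulus $\gtrsim1/|\sigma|$. This is the bound on $W$. The bound on $G$ follows from Grönwall's inequality on a fixed real interval. ∎

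### 3.3. Estimates near the cut

We fix $\psi_1=\arcsin0.49$ and $\psi_2=\arcsin0.493$, so that
$$
8.11<4/\sin\psi_2<4/\sin\psi_1<8.17. \tag{3.5}
$$

**Lemma 3.3.** *Let $\Lambda(\sigma)$ be holomorphic for $|\psi|<\psi_2$ and large $|\sigma|$, with $\Lambda(\sigma)/\sigma^2\to1$. For all large $k$, the bound $|G(\sigma,\Lambda(\sigma))|\le e^{C|\sigma|}$ holds on $\{|\psi|\le\psi_1,\ 2^k\le|\sigma|\le2^{k+1}\}$ outside a union of discs whose radii sum to at most $2^k/100$.*

*Proof.* Let $\Omega_k=\{|\psi|<\psi_2,\ 2^{k-1}<|\sigma|<2^{k+2}\}$ and $\sigma_*=-i2^ke^{i\psi_1}$. We claim that there are holomorphic multiples of $R_{\mathcal H}$ and $R_\infty$ with $|R|_0\le e^{C2^k}$ on $\Omega_k$ and $|R|_0\ge e^{-C2^k}$ at $\sigma_*$.

Let $\mathsf T$ be the monodromy of (2.2) along a fixed loop around $r_+$, acting on Cauchy data at $x=0$. It is holomorphic, has norm at most $e^{C|\sigma|}$, and has eigenvalues $e^{\pm2\pi b_+\tilde\sigma}$. When these are distinct, the columns of $\mathsf T-e^{-2\pi b_+\tilde\sigma}$ are multiples of the data of $R_{\mathcal H}$. At $\sigma_*$ this matrix has large trace, so one of its columns has the required properties.

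For $R_\infty$, solve the Volterra equation for $e^{-i\sigma x}u$ along the ray $x_1+e^{3\pi i/4}[0,\infty)$, with $x_1$ large and fixed. On this ray $\operatorname{Im}(\sigma x)$ increases and $|\lambda D+V|\le C|\sigma|^2|x|^{-2}$. This gives $|R_\infty|_0\le e^{C|\sigma|}$. The same argument on the real axis bounds the solution $u\sim e^{-i\sigma x}$. The Wronskian of the two has modulus $2|\sigma|$, so $|R_\infty|_0\ge e^{-C|\sigma|}$. The claim is proved.

By (3.5), Proposition 3.2 applies at $\sigma_*$. The Wronskian of our two solutions is thus at least $e^{-C2^k}$ at $\sigma_*$, and at most $e^{C2^k}$ on $\Omega_k$. Now apply Lemma 2.1 in the variable $2^{-k}\sigma$. ∎

## 4. The angular equation

### 4.1. Jost functions

With $p=z^2-1$, the angular equation is
$$
(pu')'=(m^2/p+\sigma^2p+\Lambda)u. \tag{4.1}
$$
We consider it in the plane slit along $(-\infty,-1]\cup[1,\infty)$, and write $[u,v]=p(u'v-uv')$. Let $S\sim(1-z^2)^{|m|/2}$ be the regular solution at $z=1$. Let $h_+\sim z^{-1}e^{-\sigma z}$ as $z\to\infty$ in the closed upper half plane, and let $h_-(z)=h_+(-z)$. Put
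$$
A_\pm=[S,h_\pm],\qquad A_0=[h_-,h_+],\qquad F=S(0)S'(0).
$$
The kernel of $(P(\sigma)-\Lambda)^{-1}$ is
$$
-S(\max(z,z'))\,S(-\min(z,z'))/(2F), \tag{4.2}
$$
so the eigenvalues are the zeros of $F$. Evaluating the brackets at $z=0$ gives
$$
A_+^2-A_-^2=-2FA_0. \tag{4.3}
$$

We use the variables
$$
\epsilon=\Lambda/\sigma^2,\qquad\eta=\Lambda/\sigma,\qquad\nu=|\sigma|+|\Lambda|.
$$
For a large $R_0=R_0(m)$, let $\mathcal R$ be the set of all $(\sigma,\Lambda)$ with $\sigma\in\mathcal Q$, $|\sigma|\ge R_0$, and $\Lambda$ in the half strip (2.1). On $\mathcal R$ we have $\operatorname{Im}\epsilon\ge0$ and $\operatorname{Re}\eta\ge0$. Let $\mathcal G$ be what remains of $\mathcal R$ after removing the two sets
$$
\begin{aligned}
\mathcal B_1&=\{\psi\le0.52,\ \ -\tfrac\pi{12}<\arg\eta<10^{-3},\ \ |\eta|+2|m|+1<2\operatorname{Re}\eta\},\\
\mathcal B_2&=\{\psi>0.52,\ \ |\epsilon|<2.02\sin\psi\}.
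\end{aligned}
$$
Note that $2.02\sin0.52>1$. On $\mathcal R\cap\mathcal B_1$, the inequality $|\operatorname{Im}\Lambda|\le|\operatorname{Im}\sigma^2|$ gives $|\epsilon|\le\sin1.04/\cos0.521<0.995$.

The set $\mathcal G$ is simply connected. Indeed, for $\psi\le0.52$ its fibers are star-shaped about $\Lambda=0$. For $\psi>0.52$ they lie in $\operatorname{Im}\eta>0$, because the rest of the half strip is the triangle with vertices $\eta=0,\ \sigma,\ 2\operatorname{Re}\sigma$. Rotation at fixed $|\Lambda|$ retracts these fibers into the positive real axis.

On $\mathcal G$ we put $j=1$ if $\operatorname{Im}\eta\ge0$, and $j=2$ otherwise. For $\epsilon$ in the upper half plane, with boundary values taken from above, define
$$
\begin{aligned}
K_1&=\int_0^{\pi/2}\frac{d\alpha}{(\cos^2\alpha-\epsilon)^{1/2}},& E_1&=\int_0^{\pi/2}(\cos^2\alpha-\epsilon)^{1/2}d\alpha,\\
K_2&=\int_0^{\pi/2}\frac{d\alpha}{(\cos^2\alpha+\epsilon\sin^2\alpha)^{1/2}},& E_2&=\int_0^{\pi/2}\frac{(1-\epsilon)\cos^2\alpha\,d\alpha}{(\cos^2\alpha+\epsilon\sin^2\alpha)^{1/2}}.
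\end{aligned}
$$
These complete elliptic integrals satisfy $E_j(0)=1$ and $E_j'=-K_j/2$, and $K_j=\frac12\log\frac1{|\epsilon|}+O(1)$ near $0$. Each square root stays in one quadrant, so
$$
|K_j|\gtrsim(1+|\epsilon|)^{-1/2},\qquad|E_1|\gtrsim(1+|\epsilon|)^{1/2},\qquad|E_2|\gtrsim|1-\epsilon|(1+|\epsilon|)^{-1/2}. \tag{4.4}
$$

**Lemma 4.1.** *We have $A_+\ne0$ on $\mathcal R$, $A_-\ne0$ on $\mathcal G$, and $A_0\ne0$ on $\mathcal R\cap\{\psi\le0.52,\ |\epsilon|\le0.995\}$. Moreover:*

1. *On these three sets, respectively,*
$$
\partial_\eta\log A_+^2=K_2+\mathcal E,\qquad\partial_\eta\log\frac{A_+}{A_-}=K_j+\mathcal E,\qquad\partial_\eta\log\frac{A_+^2}{A_0}=K_1+\mathcal E,
$$
*with errors $\mathcal E=O\bigl(\frac{\log(2+|\eta|)}{1+|\eta|}\bigr)$. For $|\eta|\le1$, replace $K_1$ and $K_2$ by $\frac12\log|\sigma|$.*
2. *For $\Lambda=0$ and $\psi\le0.52$, we have $\log A_\pm=\mp\sigma+\frac{1-|m|}2\log|\sigma|+O(1)$ and $|A_0|\asymp|\sigma|$.*
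3. *For $|\Lambda|\le10|\sigma|^2$ we have $|S|\le e^{C|\sigma|}$ on $[0,1]$. If in addition $(\sigma,\Lambda)\in\mathcal R$, then $|A_0/A_+^2|\le e^{C|\sigma|}$.*

*Proof.* • *Choice of rays.* Let $\Gamma_\pm$ be the ray $z=1\pm s/\sigma$, $s>0$. For $\psi$ close to $\frac\pi2$, replace $\Gamma_-$ by $z=1+se^{-3\pi i/4}$. With $y=|z-1|$, we then have $|p|\asymp y(1+y)$. On $\Gamma_\pm$ put $\kappa=\pm\sigma(1+\epsilon/p)^{1/2}$, the root tending to $1$ at infinity. We claim that
$$
\operatorname{Re}(\kappa\,dz)\gtrsim|\kappa||dz|,\qquad|\kappa|\asymp|\sigma|+|\Lambda/p|^{1/2}, \tag{4.5}
$$
on $\Gamma_+$ for parameters in $\mathcal R$, and on $\Gamma_-$ for parameters in $\mathcal G$.

There is one exception, namely $\Gamma_-$ at points of $\mathcal G$ with $\psi\le0.52$ and $-\frac\pi{12}<\arg\eta<10^{-3}$. There $\eta$ is bounded, and (4.5) holds for $y\ge B/\nu$ with $B$ large, because $\epsilon/p$ is small.

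Suppose (4.5) fails along a sequence on the rays $1\pm s/\sigma$. There $\epsilon/p=\Lambda/(s(s\pm2\sigma))$, and failure means that this is asymptotic to a number in $(-\infty,-1]$. Hence
$$
\Lambda=(\mp2v\sigma-wv^2)(1+o(1)),\qquad v>0,\quad0\le w\le1.
$$
For the upper sign, compare with $2\psi-\pi\le\arg\Lambda\le0$. This forces $\psi\to0$, $\arg\Lambda\to-\pi$ and $|\epsilon|\to\infty$, contradicting $\operatorname{Re}\Lambda\ge-|\sigma|^2$.

For the lower sign, $\psi$ stays away from $\frac\pi2$, so $\arg\Lambda$ stays away from $0$, and $\epsilon$ is bounded by (2.1). The bound $|\operatorname{Im}\Lambda|\le|\operatorname{Im}\sigma^2|$ now gives $v\le(1+o(1))\operatorname{Re}\sigma$. It follows that
$$
|\epsilon|\le(2+o(1))\sin\psi,\qquad-\tfrac\psi2-o(1)\le\arg\eta\le o(1).
$$
This is impossible in the nonexceptional part of $\mathcal G$, since $0.26<\frac\pi{12}$.

On the replacement ray, consider a sequence with $\psi\to\frac\pi2$, so that $\arg\epsilon\to0$. Failure means $\epsilon=-p(1-iw)(1+o(1))$ with $w\ge0$. Here $-p=s(\sqrt2+i(\sqrt2-s))$. Comparing arguments gives $s=\sqrt2(1-w)+o(1)$, and then $\epsilon=2(1-w)(1+w^2)+o(1)$ has modulus at most $2+o(1)$. This is impossible in $\mathcal G$, and the claim is proved.

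• *Solutions along the rays.* For a solution $u$, the quotient $\zeta=u'/(\kappa u)$ satisfies
$$
\zeta'=\kappa(1-\zeta^2)+O(1/y)
$$
for $|\zeta|\le2$ and $y\ge B/\nu$. In this range $y|\kappa|\gtrsim\sqrt B$. By (4.5), for large $B$ a small disc about $1$ is invariant and contracting for increasing $y$. The same holds for a disc about $-1$ and decreasing $y$. In these discs, comparison with multiples of $(y|\kappa|)^{-1}$ gives $\zeta=\pm1+O((y|\kappa|)^{-1})$. The solutions $h_\pm$ start at $\zeta=-1$ at infinity.

To treat $S$, put $z=1+X/\nu$. As $|\sigma|\to\infty$ along a subsequence, (4.1) tends to
$$
2(Xu')'=\Bigl(\frac{m^2}{2X}+\hat\Lambda+2\hat\sigma^2X\Bigr)u,\qquad|\hat\Lambda|+|\hat\sigma|=1, \tag{4.6}
$$
and $\nu^{|m|/2}S$ tends to its regular solution. If $\hat\sigma=0$, this is a multiple of $I_{|m|}((2\hat\Lambda X)^{1/2})$, which grows exponentially along the ray. If $\hat\sigma\ne0$, then (4.6) reduces to Whittaker's equation. Its regular solution is recessive on $\Gamma_\pm$ only at the Laguerre values $\hat\Lambda/\hat\sigma=\mp2(2n+|m|+1)$, $n\in\mathbb N_0$. These are not limit values of $\eta$ in $\mathcal R$, respectively in $\mathcal G$.

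By compactness, we can thus fix $B$ so that $S$ has $\zeta$ close to $1$ at $y=B/\nu$. Therefore $A_\pm\ne0$, and
$$
g_\pm:=\frac{Sh_\pm}{A_\pm}=\frac{1+O((y|\kappa|)^{-1})}{2p\kappa},\qquad y\ge B/\nu.
$$
For $y\le B/\nu$, the rescaled equation gives $g_\pm=O(1+|\log(\nu y)|)$.

• *Logarithmic derivatives.* We have $[\partial_\Lambda S,h_\pm]'=Sh_\pm=-[S,\partial_\Lambda h_\pm]'$. The first bracket vanishes at $z=1$ and the second at infinity. Hence $\partial_\Lambda\log A_\pm=\int_{\Gamma_\pm}g_\pm\,dz$. The error terms above contribute
$$
O\Bigl(\frac1\nu+\int_{B/\nu}^\infty\frac{dy}{y(|\Lambda|+|\sigma|^2y)}\Bigr)=O\Bigl(\frac{\log(2+|\eta|)}\nu\Bigr).
$$
For bounded $\eta$, the main term is $\pm\frac1{4\sigma}(\log|\sigma|+O(1))$. Otherwise it equals $\frac12J_\pm+O(1/\nu)$, where $J_\pm=\int_{\Gamma_\pm}dz/(p\kappa)$.

For $A_0$, use the line $z=s/\sigma$, $s\in\mathbb R$. On it $|p|\ge1$, so $|\epsilon/p|\le0.995$. The same argument, now without a singular endpoint, gives $A_0\ne0$ and
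$$
\partial_\Lambda\log A_0=J_0+O(|\sigma|^{-2}),\qquad J_0=\int_{s>0}\frac{dz}{p\kappa}=O(|\sigma|^{-1}).
$$

It remains to evaluate the integrals. Take $\psi=0$. For $0<\epsilon<1$, rotate $\Gamma_\pm$ to $(1,\infty)$ and substitute $z=1/\sin\alpha$. This gives $\sigma J_\pm=\pm K_2$. For $\epsilon<0$, deform $\Gamma_\pm$ into the segment from $1$ to $0$ followed by $\pm i[0,\infty)$. This gives $\sigma J_\pm=\pm K_1+\sigma J_0$. Analytic continuation in the parameters now yields (1).

• *The remaining assertions.* For $\Lambda=0$, the function $v=p^{1/2}h_\pm$ solves $v''=(\sigma^2+(m^2-1)p^{-2})v$. Apply Volterra iteration from infinity and rescale as in (4.6). One finds that $e^{\pm\sigma}|\sigma|^{(|m|-1)/2}A_\pm$ converges as $|\sigma|\to\infty$, uniformly in $\psi$. The limit is a Wronskian for (4.6), which is nonzero by the second step. Volterra iteration on $z=s/\sigma$ gives $|A_0|\sim2|\sigma|$. This proves (2).

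At $y=B/\nu$, the Cauchy data of $S$ and of $h_+/A_+=g_+/S$ are bounded by a power of $\nu$. Continue them along the circle $y=B/\nu$ to the interval $(0,1)$, and then to $z=0$. With $w=|\sigma||p|^{1/2}+|m|+1$, the quantity $|u|+|pu'|/w$ has logarithmic derivative at most $Cw/|p|$. The integral of this along the path is at most $C|\sigma|+O(\log|\sigma|)$. Since $A_0=2h_+(0)h_+'(0)$, this proves (3). ∎

### 4.2. Location and labelling of the eigenvalues

**Proposition 4.2.** *For large $R_0$, every point of $\Sigma\cap\mathcal R$ outside $\mathcal G$ satisfies $Z\le8.1$ and $\operatorname{Re}\sigma\ge\sigma_0+3$.*

*Proof.* Consider a sequence of such points with $|\sigma|\to\infty$. In $\mathcal B_2$ we have $Z\le8.08+o(1)$ and $\operatorname{Re}\sigma\to\infty$. Assume therefore that the points lie in $\mathcal B_1$.

Continuation around $z=1$ sends a solution $u$ to $(-1)^m(u+\gamma[S,u]S)$, for some constant $\gamma$. Along a subsequence, $\nu^{-|m|}\gamma$ tends to the corresponding constant for (4.6). That equation has a logarithmic solution unless $\hat\Lambda=2\hat\sigma(|m|-1-2n)$ for some $0\le n<|m|$. As $|\eta|>2|m|+1$, we conclude that $|\gamma|\gtrsim|\sigma|^{|m|}$.

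On $(1,\infty)$, the bracket of $h_+(z+i0)$ and $h_-(z-i0)$ is $\pm2\sigma$, by their asymptotics. Hence $A_0\pm\gamma A_+A_-=\pm2\sigma$ for some choice of signs. At an eigenvalue, $A_-=\pm A_+$ by (4.3), and so
$$
|\sigma|^{|m|}|A_+|^2\lesssim|\sigma|+|A_0|.
$$
Integrate Lemma 4.1(1) along the segment from $0$ to $\eta$, and use Lemma 4.1(2). The last inequality becomes
$$
\max_{j=1,2}\operatorname{Re}(\sigma E_j(\epsilon))\ge-O(\log^2(2+|\eta|)). \tag{4.7}
$$

Put $L_2=\log\epsilon$ and $L_1=\log\epsilon-i\pi$. Integrating the standard logarithmic series for $K_j$ [DLMF, 19.12.1] gives
$$
\sigma E_j=\sigma-\frac\eta4\sum_{n\ge0}\frac{c_n\epsilon^n}{n+1}(d_n-L_j),\qquad c_n=\Bigl(\frac{(1/2)_n}{n!}\Bigr)^2. \tag{4.8}
$$
Here $d_0=1+\log16>3.77$, and $0<d_n<1.28$ for $n\ge1$. Also $\sum_{n\ge1}c_n/(n+1)=\frac4\pi-1<0.274$.

In $\mathcal B_1$ we have $|\arg\eta|\le\frac\pi{12}$, $|\operatorname{Im}L_j|\le\frac{3\pi}4$, and $l:=\log\frac1{|\epsilon|}>0$. The real part of $\eta$ times the sum in (4.8) is therefore at least
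$$
|\eta|\bigl(0.965(3.77+l)-0.611-0.274(2.69+l)\bigr)\ge0.55\,|\eta|(4+l).
$$

If $|\eta|\to\infty$, then (4.7) gives $|\sigma|\mathfrak n(|\epsilon|)\le(7.3+o(1))\operatorname{Re}\sigma$. Moreover $|\lambda|\sim|\Lambda|$, so $Z\le7.3+o(1)$.

If $\eta$ stays bounded, then (4.7) and (4.8) give $\operatorname{Re}\eta\,\log|\sigma|\le4\operatorname{Re}\sigma+O(1)$. By the definition of $\mathcal B_1$, we have $\operatorname{Re}\eta\ge1$ and $|\lambda/\sigma|\le2\operatorname{Re}\eta$. Hence $Z\le8+o(1)$.

In both cases $\operatorname{Re}\sigma\to\infty$. ∎

We call a point of $\Sigma\cap\mathcal R$ *regular* if $Z>8.1$ or $\operatorname{Re}\sigma<\sigma_0+3$. The regular points form a relatively open set, which is contained in $\mathcal G$.

**Proposition 4.3.** *For large $R_0$, regular eigenvalues are algebraically simple, and those with $|\Lambda|\le3|\sigma|^2$ satisfy $\|\Pi_\Lambda\|\le e^{C|\sigma|}$. There is a locally constant integer-valued function $\operatorname{lab}\ge|m|$ on the regular points with the following properties.*

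1. *On the imaginary axis, $\Lambda_\ell$ has label $\ell$.*
2. *For fixed $L$, the points with $\operatorname{lab}\le L$ have bounded $\Lambda$ for bounded $\sigma$, and satisfy $\epsilon\to1$ as $|\sigma|\to\infty$.*
3. *For fixed $L$, large $|\sigma|$, and $\psi\le\psi_2$, these points form holomorphic graphs which continue $\Lambda_{|m|},\dots,\Lambda_L$.*

*Proof.* Fix a branch of $\Psi=\log(A_+/A_-)$ on $\mathcal G$. In Lemma 4.1(1), the error is small compared with the main term for large $|\sigma|$. For $|\eta|\le|\sigma|^{1/2}$ this holds because the main term is $\gtrsim\log|\sigma|$, and for larger $\eta$ it follows from (4.4). Thus $|\partial_\Lambda\Psi|\gtrsim(|\sigma|^2+|\Lambda|)^{-1/2}$.

At an eigenvalue, (4.3) gives
$$
\Psi\in i\pi\mathbb Z,\qquad A_+^2\,\partial_\Lambda\Psi=-A_0\,\partial_\Lambda F.
$$
Hence $\partial_\Lambda F\ne0$, and the eigenvalue is simple by (4.2). If $|\Lambda|\le3|\sigma|^2$, then Lemma 4.1(3) gives $|\partial_\Lambda F|\ge e^{-C|\sigma|}$. As $S$ is even or odd, the bound on $\Pi_\Lambda$ follows.

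The value $\Psi_\ell$ of $\Psi$ on $\Lambda_\ell$ is constant along the imaginary axis. There $K_j>0$ and $i\sigma>0$, so $\operatorname{Im}\Psi$ increases strictly with $\Lambda$. Thus $\operatorname{Im}\Psi_\ell$ increases strictly with $\ell$. Define $\operatorname{lab}$ to be the smallest $\ell\ge|m|$ with $|\Psi-\Psi_{|m|}|\le|\Psi_\ell-\Psi_{|m|}|$. This is locally constant and satisfies (1).

Next, we show that on $\mathcal G$,
$$
\Psi=-2\sigma E_j(\epsilon)+O(\log^2\nu). \tag{4.9}
$$
For $\psi\le0.52$, integrate Lemma 4.1(1) from $\Lambda=0$. For larger $\psi$, consider the eigenvalue $\Lambda_\ell$ with $\ell=\lceil|\sigma|^3\rceil$, and vary $\psi$ at fixed $|\sigma|$. Along this arc $\Psi$ is constant, while $\sigma E_1=-\frac{i\pi}2\Lambda^{1/2}+O(1)$ changes by $O(1)$. So (4.9) holds at this eigenvalue, and we integrate from there within the fiber. Now (2) follows from (4.9) and (4.4).

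By (2) and (3.5), the points in (3) satisfy $Z\ge8.11$. Their limit points are therefore regular, so they form a closed set. This set projects properly and locally homeomorphically onto the simply connected region of $\sigma$. It is thus a union of graphs, and these are identified by (1). ∎

By Schwarz reflection, the graphs in (3) extend to $|\psi|\le\psi_2$, so Lemma 3.3 applies to them.

## 5. Convergence of the expansion

### 5.1. The contribution of the branch points

Choose smooth functions $\chi_0,\chi_1$ with values in $[0,1]$ such that:

- $\chi_0=1$ on $[0,8.2]$ and $\chi_0=0$ on $[8.3,\infty]$;
- $\chi_1=0$ on $[0,\sigma_0+1]$ and $\chi_1=1$ on $[\sigma_0+2,\infty)$.

The function $\chi=\chi_0(Z)\chi_1(\operatorname{Re}\sigma)$ is locally Lipschitz. Proposition 3.2 applies on its support, and $\chi=1$ near every nonregular point of $\Sigma\cap\mathcal R$.

For $\sigma\in\mathcal Q$ with $|\sigma|\ge R_0$, put
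$$
u_\Lambda=G(\sigma,P(\sigma))\Pi_\Lambda\hat f(\sigma),\qquad U(\sigma)=\sum_{\Lambda\in\operatorname{spec}P(\sigma)}\chi(\sigma,\Lambda)\,u_\Lambda.
$$
The eigenvalues near a nonregular point contribute a holomorphic function. Hence $U$ is locally Lipschitz, and
$$
\bar\partial U=\sum_{\Lambda\ \rm regular}(\bar\partial\chi)\,u_\Lambda,
$$
where $\bar\partial\chi$ means $\partial_{\bar\sigma}[\chi(\sigma,\Lambda(\sigma))]$ along the local branch.

**Lemma 5.1.** *We have $\sum_{\Lambda\ \rm regular}|\bar\partial\chi|\,\|u_\Lambda\|=O(|\sigma|^{-\infty})\,e^{C|\operatorname{Im}\sigma|}$.*

*Proof.* There are $O(|\sigma|^2)$ nonzero terms, and the derivatives of $\chi$ in $(\sigma,\Lambda)$ are polynomially bounded. First order perturbation theory gives $|\Lambda'|\le2|\sigma|\,\|\Pi_\Lambda\|_{L^2\to L^2}$. By Propositions 3.2 and 4.3, both $\Lambda'$ and $u_\Lambda$ are $O(e^{C|\sigma|})$. This proves the claim for $\psi\le\frac\pi2-\delta'$, for any fixed $\delta'>0$.

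Now let $\psi\ge\frac\pi2-\delta'$ and $|\sigma|$ be large. A nonzero term has $8.2\le Z\le8.3$, so $\epsilon$ lies within $O(\delta')+o(1)$ of $[2.05,2.075]$. Continue its branch over the lower half disc with center $\operatorname{Re}\sigma$ and radius $\delta\operatorname{Re}\sigma$, where $\delta'\ll\delta\ll1$ are absolute constants.

As long as the branch is regular, $\Psi$ is constant on it. By (4.9), $\sigma E_1(\epsilon)$ is then constant up to $o(|\sigma|)$. The function $E_1$ extends to a conformal map near $[2,2.1]$, so $\epsilon$ changes by $O(\delta)+o(1)$, with an absolute constant. Thus $Z$ stays in a compact subinterval of $(8.1,8.4)$, and the branch exists on the whole half disc.

There $\Lambda'$ and $u_\Lambda$ are holomorphic and $O(e^{C|\sigma|})$. On the diameter, $\Pi_\Lambda$ is orthogonal, so $\Lambda'=O(|\sigma|)$, and $u_\Lambda=\Pi_\Lambda\hat\phi=O(|\sigma|^{-\infty})$ by Proposition 2.2. Seen from $\sigma$, the semicircle has harmonic measure at most $2|\operatorname{Im}\sigma|/(\delta\operatorname{Re}\sigma)\le\frac12$. The two constants theorem finishes the proof. ∎

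**Lemma 5.2.** *We have $\|U(\sigma)\|=O(|\sigma|^{-\infty})\,e^{C|\operatorname{Im}\sigma|}$.*

*Proof.* We first prove the crude bound
$$
\|U(\sigma)\|\le\exp O(|\sigma|\log|\sigma|). \tag{5.1}
$$
By Grönwall's inequality as in Lemma 4.1(3), $F$ and the norm of $F\cdot(P(\sigma)-\Lambda)^{-1}$ are at most $e^{C|\sigma|}$ for $|\Lambda|\le10|\sigma|^2$. At $\Lambda=-3|\sigma|^2$ the resolvent has norm at most $1$. Restricting (4.2) to $z>0>z'$ shows that at this point $2|F|\ge\|S\|^2_{L^2(0,1)}\gtrsim\nu^{-|m|-1}$.

For $\operatorname{Re}\sigma\ge\sigma_0$, the set $8.1<Z<8.2$ is an annulus in the $\Lambda$-plane of width $\gtrsim|\sigma|/\log|\sigma|$. Apply Lemma 2.1 in the variable $\Lambda/|\sigma|^2$, with $\delta=|\sigma|^{-2}$. It provides a concentric circle in this annulus on which the resolvent is at most $\exp O(|\sigma|\log|\sigma|)$. The eigenvalues inside the circle contribute
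$$
\frac{\chi_1}{2\pi i}\oint G(\sigma,\Lambda)(\Lambda-P(\sigma))^{-1}\hat f\,d\Lambda
$$
to $U$, and those outside are regular. Thus (5.1) follows from Propositions 3.2 and 4.3.

Let $C$ be the constant of Lemma 5.1, let $n\in\mathbb N$, and put $H=\sigma^ne^{-iC\sigma}U$. Then $\bar\partial H$ is bounded and integrable, so its Cauchy transform $H_1$ is bounded. The difference $H-H_1$ is holomorphic in $\mathcal Q\cap\{|\sigma|>R_0\}$. It is bounded on the boundary, because $U=0$ on the imaginary axis and $U$ decreases rapidly on the real axis. By (5.1), its order of growth is less than $2$. The Phragmén–Lindelöf principle for a quadrant shows that $H$ is bounded. ∎

### 5.2. Proof of the main theorems for $a\ne0$

We take $T$ larger than twice each of the finitely many exponential constants $C$ for $U$, $\bar\partial U$ and $u_\ell$ obtained from the estimates above. It depends only on $M$ and $I$. Let $t>T$.

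• *The families of modes.* By Proposition 3.2, every quasinormal mode with $\sigma\in\mathcal Q$ and $|\sigma|\ge R_0$ is regular. We assign it to the family $\mathcal M_{\ell m}$ given by its label.

Choose $L_0$ so large that the following hold. For $\ell>L_0$, the eigenvalue $\Lambda_\ell$ is simple on $|\sigma|\le2R_0$, and over $R_0\le|\sigma|\le2R_0$ it is regular with $\chi=0$. It then has label $\ell$, by continuity from the imaginary axis. All other regular points over this annulus have labels at most $L_0$.

A mode with $|\sigma|<R_0$ which lies on $\Lambda_\ell$, $\ell>L_0$, is assigned to $\mathcal M_{\ell m}$. The finitely many remaining modes are assigned to $\mathcal M_{|m|m}$. The left quadrant is treated by symmetry. Proposition 4.3 now gives Theorem 1.2, and also the finiteness of the innermost sum in (1.2).

Fix $\ell$. By Proposition 4.3(2) and (3.5), a regular point with label $\ell$, large $|\sigma|$, and $\psi\ge\psi_1$ has $Z<8.2$. It therefore has $\chi=1$ and is not a quasinormal mode. Together with Proposition 4.3(3), this proves part (3) of Theorem 1.1.

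• *One family.* For large $\rho$, let $\Gamma(\rho)$ be the following contour in $\mathcal Q$. It runs from $0$ to $-i\rho$, indented as in §2.3, then along $|\sigma|=\rho$ to $\psi=\psi_1$, and then along the ray $\psi=\psi_1$ to infinity. Assuming that there is no pole on the arc, put
$$
\phi_\ell^+=\sum_{\substack{q\in\mathcal M_{\ell m}\\ \sigma\in\mathcal Q,\ |\sigma|<\rho}}\phi_q+\frac1{2\pi}\int_{\Gamma(\rho)}e^{-i\sigma t}u_\ell\,d\sigma. \tag{5.2}
$$
On the ray, $\|u_\ell\|\lesssim e^{C|\sigma|}$ by Propositions 3.2 and 4.3, so the integral converges. By the residue theorem, $\phi_\ell^+$ does not depend on $\rho$. Define $\phi_\ell^-$ in the same way in the left quadrant, with the contour oriented towards $0$.

For large $k$, Lemma 3.3 gives a radius $\rho_k\in[2^k,2^{k+1}]$ whose circle misses the exceptional discs on both sides of the cut. This radius does not depend on $f$, and $\|u_\ell\|\lesssim e^{C\rho_k}$ on both arcs. Since $\cos\psi_1>\frac12$, the arcs and rays contribute $O(e^{-(t-T)\rho_k/2})$ to $\phi_\ell^\pm$. The remaining terms add up to the bracket in (1.2). Hence the bracket converges to $\phi_\ell^++\phi_\ell^-$ at the claimed rate.

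• *Summation over the families.* For $L\ge L_0$ and $|\sigma|\ge R_0$, put
$$
U^L=U+\sum_{\operatorname{lab}\le L}(1-\chi)\,u_\Lambda.
$$
Over $R_0\le|\sigma|\le2R_0$, this is the sum of $u_\Lambda$ over all eigenvalues except the $\Lambda_\ell$ with $\ell>L$. We use that formula to extend $U^L$ to all of $\mathcal Q$. The extension has the following properties:

- It is bounded near $0$, by Lemma 2.3.
- It equals $\sum_{\ell\le L}u_\ell$ along the imaginary axis.
- Its poles in the open quadrant come from the modes in $\mathcal M_{\ell m}$ with $\ell\le L$.
- Away from the poles, $\bar\partial U^L=\sum_{\operatorname{lab}>L}(\bar\partial\chi)u_\Lambda$.

Fix a large $\rho$ for which $|\sigma|=\rho$ carries no pole of $U^L$. For $|\sigma|\ge\rho$ and $\psi\ge\psi_1$ we have $U^L=U$. For $|\sigma|\ge\rho$ and $\psi\le\psi_1$ we have
$$
U^L-\sum_{\ell\le L}u_\ell=U-\sum_{\ell\le L}\chi u_\ell.
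$$
This last function has no poles and vanishes near the imaginary axis.

Apply the Cauchy–Pompeiu formula to $e^{-i\sigma t}U^L$ between $[0,\infty)$ and $\Gamma(\rho)$. Apply it also to $e^{-i\sigma t}(U-\sum_{\ell\le L}\chi u_\ell)$ in the rest of $\mathcal Q$. The arcs at infinity do not contribute, by Lemma 5.2 and the bound $\|\chi u_\ell\|\lesssim e^{C|\sigma|}$. Adding the two identities and using (5.2), we obtain
$$
\frac1{2\pi}\int_0^\infty e^{-i\sigma t}U^L\,d\sigma=\sum_{\ell\le L}\phi_\ell^+-\frac i\pi\iint_{\mathcal Q}e^{-i\sigma t}\sum_{\operatorname{lab}>L}(\bar\partial\chi)\,u_\Lambda\,dA. \tag{5.3}
$$

Let $L\to\infty$. The area integral tends to $0$ by Lemma 5.1 and dominated convergence. For real $\sigma$, Proposition 2.2 gives $U^L=X_L\hat\phi$. Here $X_L$ is a function of the self-adjoint operator $P(\sigma)$, with values in $[0,1]$, which tends to $1$ at each eigenvalue. By dominated convergence again,
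$$
\frac1{2\pi}\int_0^\infty e^{-i\sigma t}\hat\phi\,d\sigma=\sum_{\ell\ge|m|}\phi_\ell^+.
$$

Adding the corresponding identity for the negative half line gives $\phi=\sum_\ell(\phi_\ell^++\phi_\ell^-)$. All limits hold in $\|\cdot\|$ for every $N$, locally uniformly in $t>T$. Derivatives in $t$ only insert powers of $\sigma$, which the estimates absorb. Since $T$ does not depend on $m$, we may sum over $m$. This proves Theorem 1.1 for $a\ne0$. ∎

### 5.3. The Schwarzschild case

For $a=0$ we have $\Lambda_\ell=\ell(\ell+1)$, and the projectors do not depend on $\sigma$. It therefore suffices to treat one $\ell$, with constants $C$ independent of $\ell$. The results of §2 remain valid.

Put $r_*=r+2M\log(r/2M-1)$. Its only critical point is $r=0$, where $\operatorname{Re}r_*=0$. As in Lemma 3.1, $r(x)$ extends to both half planes. For $\psi\ge\psi_1$, it stays away from $0$ on the line $x=y(i+\tan\frac\psi2)$, so the potential is bounded there. On this line $\arg(\sigma\dot x)=\psi/2$.

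Hence (3.4) holds with $\kappa=\sigma$ for large $|\sigma|$, and the conclusions of Proposition 3.2 hold for $\psi\ge\psi_1$. The proof of Lemma 3.3 then applies to the constant function $\Lambda_\ell$.

For $t>T$ and each $n$, the Phragmén–Lindelöf principle shows that $\sigma^ne^{-i\sigma t}u_\ell$ is bounded for large $|\sigma|$ in the sector $\psi_1\le\psi\le\frac\pi2$. We may therefore deform $[0,\infty)$ into $\Gamma(\rho)$ and conclude as in the second step of §5.2. This completes the proof of Theorem 1.1. ∎

## References

[And97] N. Andersson, Evolving test fields in a black-hole geometry, *Phys. Rev. D* 55 (1997).

[AAG23] Y. Angelopoulos, S. Aretakis, D. Gajic, Late-time tails and mode coupling of linear waves on Kerr spacetimes, *Adv. Math.* 417 (2023).

[BM93] A. Bachelot, A. Motet-Bachelot, Les résonances d'un trou noir de Schwarzschild, *Ann. Inst. H. Poincaré Phys. Théor.* 59 (1993).

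[Bey99] H. Beyer, On the completeness of the quasinormal modes of the Pöschl–Teller potential, *Comm. Math. Phys.* 204 (1999).

[BH08] J.-F. Bony, D. Häfner, Decay and non-decay of the local energy for the wave equation on the de Sitter–Schwarzschild metric, *Comm. Math. Phys.* 282 (2008).

[CDOW13] M. Casals, S. Dolan, A. Ottewill, B. Wardell, Self-force and Green function in Schwarzschild spacetime via quasinormal modes and branch cut, *Phys. Rev. D* 88 (2013).

[CKNO26] M. Casals, C. Kavanagh, J. Neef, A. Ottewill, High-order gravitational late-time tails in Kerr spacetime, arXiv:2607.12151.

[CKO16] M. Casals, C. Kavanagh, A. Ottewill, High-order late-time tail in a Kerr spacetime, *Phys. Rev. D* 94 (2016).

[DRS16] M. Dafermos, I. Rodnianski, Y. Shlapentokh-Rothman, Decay for solutions of the wave equation on Kerr exterior spacetimes III, *Ann. of Math.* 183 (2016).

[DLMF] *NIST Digital Library of Mathematical Functions.*

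[DSS12] R. Donninger, W. Schlag, A. Soffer, On pointwise decay of linear waves on a Schwarzschild black hole background, *Comm. Math. Phys.* 309 (2012).

[Dya11] S. Dyatlov, Quasi-normal modes and exponential energy decay for the Kerr–de Sitter black hole, *Comm. Math. Phys.* 306 (2011).

[GW24] D. Gajic, C. Warnick, Quasinormal modes on Kerr spacetimes, preprint (2024).

[HW74] J. Hartle, D. Wilkins, Analytic properties of the Teukolsky equation, *Comm. Math. Phys.* 38 (1974).

[Hin22] P. Hintz, A sharp version of Price's law for wave decay on asymptotically flat spacetimes, *Comm. Math. Phys.* 389 (2022), 491–542.

[HG82] C. Hunter, B. Guerrieri, The eigenvalues of the angular spheroidal wave equation, *Stud. Appl. Math.* 66 (1982).

[KH07] U. Keshet, S. Hod, Analytic study of rotating black-hole quasinormal modes, *Phys. Rev. D* 76 (2007).

[Lea86] E. Leaver, Spectral decomposition of the perturbation response of the Schwarzschild geometry, *Phys. Rev. D* 34 (1986).

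[Lev64] B. Ya. Levin, *Distribution of zeros of entire functions*, Amer. Math. Soc., 1964.

[LO24] J. Luk, S.-J. Oh, Late time tail of waves on dynamic asymptotically flat spacetimes of odd space dimensions, arXiv:2404.02220.

[MN03] L. Motl, A. Neitzke, Asymptotic black hole quasinormal frequencies, *Adv. Theor. Math. Phys.* 7 (2003).

[Olv74] F. Olver, *Asymptotics and special functions*, Academic Press, 1974.

[Pet26] P.-B. Peters, Price's law for scalar waves on 1+4 dimensional subextremal Myers–Perry spacetimes, arXiv:2610.33812.

[Pri72] R. Price, Nonspherical perturbations of relativistic gravitational collapse I, *Phys. Rev. D* 5 (1972).

[SR15] Y. Shlapentokh-Rothman, Quantitative mode stability for the wave equation on the Kerr spacetime, *Ann. Henri Poincaré* 16 (2015), 289–345.

[Stu24] T. Stucker, Quasinormal modes for the Kerr black hole, preprint (2024).

[Tat13] D. Tataru, Local decay of waves on asymptotically flat stationary space-times, *Amer. J. Math.* 135 (2013).

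[Vas13] A. Vasy, Microlocal analysis of asymptotically hyperbolic and Kerr–de Sitter spaces, *Invent. Math.* 194 (2013).

[Whi89] B. Whiting, Mode stability of the Kerr black hole, *J. Math. Phys.* 30 (1989).
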